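\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}

\newcommand{\df}{\mathrm{d}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Dir}{\mathcal{D}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{\bf Polynomial mixing of the worm algorithm\\ for the Bose--Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article bounds the mixing time of the continuous-time worm algorithm for soft-core lattice bosons with on-site repulsion.
On every graph with nonnegative hopping amplitudes, in every external potential and at every temperature, a Metropolis worm chain started from the vacuum is shown to mix in time polynomial in the number of sites, the dimensionless couplings and the logarithm of the inverse error.
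Neither imaginary time nor the occupation numbers are truncated or discretized.
When several worms are allowed, the same holds at fixed particle number.
The proof decomposes a pair of world-line configurations into loops that reflect off the interaction, and derives a weak Poincar\'e inequality.
The theory is applied to a Metropolis sampler, to samplers with strictly local updates, and to the canonical partition function.
\end{abstract}

\section{Introduction}\label{sec:intro}

The Bose--Hubbard model \citep{fisher} is the basic model of interacting bosons on a lattice.
Its thermal properties are usually computed with the worm algorithm of \citet{pst}; see \citet{sadoune} for a modern implementation.
This is a Markov chain on world-line configurations in continuous imaginary time.
It opens a world line, moves the loose ends around, and closes the line again.
The aim of this article is to prove that such a chain mixes in polynomial time.

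Let $V$ be a finite set of sites, with bosonic operators $a_x, a_x^\dagger$ and $n_x=a_x^\dagger a_x$.
The Hamiltonian is
\[
H=-\sum_{x,y\in V}t_{xy}\,a_y^\dagger a_x+E(n),\qquad
E(n)=\sum_{x\in V}\Big[U_x\binom{n_x}{2}-\mu_xn_x\Big],
\]
where $t_{xy}=t_{yx}\ge0$, $t_{xx}=0$, $U_x>0$ and $\mu_x\in\mathbb R$.
The inverse temperature $\beta$ is absorbed into the couplings, so the Gibbs state is proportional to $e^{-H}$.
The size of an instance is measured by an integer $\Lambda\ge10$ such that, for all $x$,
\[
|V|\le\Lambda,\qquad \sum_yt_{xy}\le\Lambda,\qquad |\mu_x|\le\Lambda,\qquad \Lambda^{-1}\le U_x\le\Lambda .
\]
For fixed physical couplings, bounded degree and $\beta\ge1$, one can take $\Lambda=O(|V|+\beta)$.

Rigorous mixing bounds for algorithms of this kind have so far concerned spin systems.
\citet{cght} treated the worm process of the classical Ising model.
\citet{crosson} treated path integral Monte Carlo for one-dimensional chains, with polynomial bounds when $\beta=O(\log|V|)$.
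\citet{bravyi} approximated the partition function of the ferromagnetic XY model, that is, of hard-core bosons in the grand canonical ensemble, by a reduction to perfect matchings.
The closest result is that of \citet{rayudu}, who proved polynomial mixing of a time-discretized worm (operator-loop) chain for the spin-$1/2$ XY model.
They named the extension to Bose--Hubbard models as an open direction.
For the Bose--Hubbard model itself, \citet{becker} proved that a quantum Gibbs sampler has a positive spectral gap, but their lower bound is exponentially small.

Theorem~\ref{thm:main} below gives polynomial mixing for the soft-core model, in both the grand canonical and the canonical ensemble.
Like that of \citet{rayudu}, the proof follows the canonical path and encoding method of \citet{js}; see also \citet{mcquillan}.
Three additional difficulties have to be handled.
First, the interaction is not additive when world lines are exchanged between two configurations.
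Here its cross term is expanded into ``bars'' at which the exchanged path turns around.
Bars of this type are familiar from loop representations of quantum antiferromagnets \citep{an,ueltschi}.
Second, hopping events can be arbitrarily close in continuous time, which creates bottlenecks along the natural paths.
These are bypassed by lengthening the worm slightly at both ends.
Third, a single loop can change the particle number by a large amount.
At fixed particle number, two worms are therefore moved against each other, as in the mountain climbing problem \citep{whittaker}.
This step plays the role of the balanced orderings of \citet{morris}.

The degree of the polynomial obtained is large and has not been optimized.
The result excludes superpolynomial slowing down, but it does not account for the short autocorrelation times seen in practice.

The main result is stated next.
Section~\ref{sec:prelim} collects estimates on the stationary distribution.
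Section~\ref{sec:main} develops the decomposition and proves the theorem.
Section~\ref{sec:examples} gives three applications, and Section~\ref{sec:discussion} discusses what remains open.
The proofs of four lemmas are placed in the Supplement.

\subsection{Conditions for polynomial mixing: An overview}\label{ssec:overview}

Time is the circle $\mathbb R/\mathbb Z$, drawn vertically.
A \emph{configuration} $\xi$ consists of finitely many events at distinct times, together with right-continuous functions $n_x(\tau)\in\{0,1,\dots\}$, $x\in V$, that change only at events.
There are three kinds of event.
A \emph{kink} $(x,y,\tau)$, with $t_{xy}>0$, lowers $n_x$ and raises $n_y$ by one.
A \emph{head} $(x,\tau)$ lowers $n_x$ by one, and a \emph{tail} $(x,\tau)$ raises it by one.
Heads and tails are called \emph{ends}.
A head $(x,\tau)$ or a kink $(x,y,\tau)$ is a \emph{departure} from $x$.

Let $K$ be the number of kinks, and $r$ the number of heads, which equals the number of tails.
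The configuration is \emph{closed} if $r=0$.
Put
\[
M(\tau)=\sum_xn_x(\tau),\qquad \bar n=\int_0^1M(\tau)\,\df\tau,\qquad |\xi|=K+r+M(0).
\]
Note that $M(\tau)\le|\xi|$ for all $\tau$.
The reference measure $\df\xi$ is counting measure for $n(0)$ times the Lebesgue--Poisson measure for the set of events.
The latter sums over the types and sites of $k$ events, integrates over their times, divides by $k!$, and sums over $k$.
Given $\eta\in(0,1]$ and a function $\varphi\ge0$, define
\[
w(\xi)=\eta^{2r}\prod_{\text{kinks}}t_{xy}\prod_{\text{departures}}n_x(\tau-)\;
\exp\Big\{-\int_0^1E(n(\tau))\,\df\tau-\varphi(\bar n)\Big\}.
\]
The algorithm samples from $\pi(\df\xi)\propto w(\xi)\,\df\xi$ on a set $\Omega$, and measurements are taken on a target set $\mathsf T\subset\Omega$.
Two settings are considered.
\begin{itemize}
\item[(G)] \emph{Grand canonical, one worm.} Here $\Omega=\{r\le1\}$, $\varphi=0$, $\Lambda^{-4}\le\eta\le1$, and $\mathsf T=\{r=0\}$.
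\item[(C)] \emph{Canonical, $N<\Lambda$ particles.} Here $\Omega$ is the set of all configurations, $\varphi(s)=\Lambda^4|s-N|$, $\eta=\Lambda^{-4}$, and $\mathsf T=\{r=0,\ M(0)=N\}$.
\end{itemize}
In each case $\pi(\cdot\mid\mathsf T)$ is exactly the world-line measure of the corresponding Gibbs state.
Canonical simulations with several worms have been used in practice \citep{rousseau}.

Fix a step size $\Delta\in[\Lambda^{-1},1/4]$.
The moves are the following.
\begin{itemize}
\item \emph{Open.} For $x\in V$, a time $\tau$ and $s\in(0,\Delta)$, add a tail $(x,\tau)$ and a head $(x,\tau+s)$, and raise $n_x$ by one on $[\tau,\tau+s)$. The inverse move is a \emph{close}.
\item \emph{Shift.} Change the time of one end by $s\in(-\Delta,\Delta)$, and adjust the occupation of its site by one on the interval that is swept.
\item \emph{Jump.} For an end $(x,\tau)$, a site $y$ with $t_{xy}>0$ and $s\in(0,\Delta)$, move the end to $(y,\tau)$.
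For a head, insert the kink $(x,y,\tau-s)$ and transfer one particle from $x$ to $y$ on $[\tau-s,\tau)$.
For a tail, insert the kink $(y,x,\tau+s)$ and transfer one particle from $x$ to $y$ on $[\tau,\tau+s)$.
The inverse move is an \emph{anti-jump}.
\end{itemize}
A move is available if all occupations remain nonnegative.
Its interval may contain other events; Section~\ref{ssec:local} treats the case where this is restricted.
Let $\rho(\xi,\df\zeta)$ be the measure on outcomes obtained by summing over all discrete choices and integrating $\tau$ (for an open) and $s$ (for an open, shift or jump) with respect to Lebesgue measure.
Each available close or anti-jump thus has mass one.

\begin{theorem}\label{thm:main}
In setting {\rm(G)} or {\rm(C)}, let $P$ be a Markov transition kernel on $\Omega$ that satisfies the following conditions.
\begin{enumerate}
\item[{\rm(H1)}] $\pi P=\pi$, and $P(\xi,\{\xi\})\ge1/2$ for all $\xi$.
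\item[{\rm(H2)}] For a constant $c_0\geq 0$ and all $\xi\in\Omega$, as measures on $\Omega$,
\[
P(\xi,\df\zeta)\ge(\Lambda+|\xi|)^{-c_0}\min\{1,w(\zeta)/w(\xi)\}\,\rho(\xi,\df\zeta).
\]
\end{enumerate}
Then there is a constant $c$, depending only on $c_0$, such that for every initial distribution $\nu\le B\pi$ and every $\epsilon\in(0,1)$,
\[
\|\nu P^k-\pi\|_{\rm TV}\le\epsilon\qquad\text{whenever}\qquad k\ge\big(\Lambda+\log(B/\epsilon)\big)^c .
\]
From the vacuum $n\equiv0$, it suffices that $k\ge(\Lambda+\log(1/\epsilon))^c$.
Moreover, $\pi(\mathsf T)\ge\Lambda^{-c}$ in {\rm(G)} and $\pi(\mathsf T)\ge1/7$ in {\rm(C)}.
\end{theorem}

Condition (H2) says that each move is attempted with inverse polynomial probability and accepted as in the Metropolis rule.
Further move types are allowed, and $P$ need not be reversible.
An explicit kernel with $c_0=3$ is given in Section~\ref{ssec:metropolis}.

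\section{Preliminaries}\label{sec:prelim}

The Lebesgue--Poisson measure $\df S$ on finite sets of events satisfies, for $h\ge0$,
\begin{equation}\label{eq:mecke}
\begin{aligned}
\int\sum_{S'\subset S}h(S',S\setminus S')\,\df S&=\iint h(S',S'')\,\df S'\,\df S'',\\
\iint h(S\cup\{e\},e)\,\df e\,\df S&=\int\sum_{e\in S}h(S,e)\,\df S .
\end{aligned}
\end{equation}
Both identities follow directly from its definition.

Let $H_M$ be the restriction of $H$ to $M$ particles, and let $Z_M=\Tr e^{-H_M}$.
Write $n!=\prod_xn_x!$, and let $e_x$ be the unit vector at $x$.
In the basis $|n)=\sqrt{n!}\,|n\rangle$, one has $a_x|n)=n_x|n-e_x)$ and $a_x^\dagger|n)=|n+e_x)$.
Give a trajectory of kinks on $[0,1]$ the weight $w$ with $\varphi=0$.
By the Dyson expansion, the total weight of the trajectories from $n$ to $\tilde n$ is
\begin{equation}\label{eq:dyson}
T(n,\tilde n)=\sqrt{n!/\tilde n!}\;Q(n,\tilde n),\qquad Q(n,\tilde n)=\langle\tilde n|e^{-H}|n\rangle .
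\end{equation}
In particular, the closed configurations with $M$ particles have total weight $e^{-\varphi(M)}Z_M$.

Let $\Omega^*=\{r\le2\}$ in (G), and $\Omega^*=\Omega$ in (C).
Denote by $Y_0$, $Y$ and $Y^*$ the integrals of $w$ over $\{r=0\}$, $\Omega$ and $\Omega^*$, respectively.
Let $\pi_0=\pi(\cdot\mid r=0)$.
The next two lemmas are proved in Sections~\ref{app:size} and~\ref{app:ratio} of the Supplement.

\begin{lemma}\label{lem:size}
The integral of $2^{|\xi|}w(\xi)$ over all configurations is at most $e^{14\Lambda^4}$.
\end{lemma}

\begin{lemma}\label{lem:ratio}
In {\rm(G)}, $Y^*\le\Lambda^{C}Y_0$ for an absolute constant $C$. In {\rm(C)}, $Y^*\le7Z_N\le7Y_0$.
\end{lemma}

The vacuum is an atom of weight $e^{-\varphi(0)}\ge e^{-\Lambda^5}$.
By Lemma~\ref{lem:size}, its probability under $\pi$ is at least $e^{-3\Lambda^5}$, and
\begin{equation}\label{eq:tail}
\pi(|\xi|>L)+\pi_0(|\xi|>L)\le e^{3\Lambda^5}2^{-L}.
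\end{equation}

Define the Dirichlet form $\Dir(f)=\frac12\iint(f(\xi)-f(\zeta))^2\,\pi(\df\xi)P(\xi,\df\zeta)$.
Under (H1), $P=(I+P_1)/2$ for a contraction $P_1$ of $L^2(\pi)$.
As in \citet{fill}, the adjoint $P^*$ therefore satisfies
\begin{equation}\label{eq:lazy}
\|P^*f\|^2\le\tfrac12\|f\|^2+\tfrac12\langle f,P_1f\rangle=\|f\|^2-\Dir(f).
\end{equation}

\section{Convergence Analysis}\label{sec:main}

Throughout this section, fix an integer $L\ge\Lambda$ and a number $0<\delta\le L^{-6}$ such that $1/\delta$ is an integer.
Write $a\lesssim b$ if $a\le\delta^{-C}b$ for a constant $C$ that depends only on $c_0$.
The \emph{grid times} $(j+\frac12)\delta$ cut the circle into \emph{slabs} of length $\delta$, and a \emph{cell} is a site together with a slab.
The grid is a device of the proof and plays no role in the algorithm.
Null sets on which times coincide are ignored.

\subsection{Decomposition of a pair of configurations}\label{ssec:decomposition}

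Two configurations $\omega$ and $\omega'$ can be added by uniting their events and adding their occupations.
The goal is to describe the ways of splitting the sum into a red and a blue part.

Let $\gamma$ be a configuration with $|\gamma|\le2L$ and occupations $m_x(\tau)$.
Draw $m_x(\tau)$ numbered vertical strands above $x$, for $0\le\tau<1$.
An arriving particle starts a new strand, which receives the highest number.
A \emph{diagram} over $\gamma$ consists of the following data:
\begin{enumerate}
\item[(i)] for each departure, the strand that stops there (the others are renumbered in order);
\item[(ii)] for each $x$, a bijection gluing the strands at time $1-$ to those at time $0$;
\item[(iii)] a finite set of \emph{bars}, each given by a site, a time, and an unordered pair of strands present there.
\end{enumerate}

The \emph{links} of a diagram are the kinks and ends of $\gamma$, and the \emph{grid points} where a strand meets a grid time.
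Links and bars divide the strands into \emph{pieces}.
A \emph{junction} is a place where a link is attached to a piece.
An end has one junction, and every other link has two.
The cell of a junction is the cell of its piece.
The set of junctions depends only on $\gamma$, and its size is $\lesssim1$.

At each bar, disconnect the two lower pieces from the two upper ones, join the lower two to each other, and join the upper two to each other.
The pieces now form curves, each contained in one cell.
A curve that is not closed runs between two junctions, and is called a \emph{segment}.
Links and segments are called \emph{elements}.
There are $\lesssim1$ elements, however many bars there are.
Joined at the junctions, the elements form disjoint cycles and $r(\gamma)$ paths, and the paths terminate at the ends of $\gamma$.

A \emph{colored diagram} $\sigma$ is a diagram in which every link and every piece is red or blue, subject to one rule:
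at each bar, the two lower pieces have different colors, and so do the two upper pieces.
To \emph{flip} an element is to reverse all its colors.
This preserves the rule.
Along a curve, the color changes exactly when the vertical direction does.
A closed curve thus has equally many red and blue pieces at each time.

A \emph{defect} is a junction where the link and the piece have different colors.
Follow the world line through it in the direction of increasing time.
It is a \emph{head defect} if the color turns from red to blue, and a \emph{tail defect} otherwise.

Let $n_x(\tau)$ and $n'_x(\tau)$ be the numbers of red and blue strands, and let $\Phi(\sigma)=\varphi(\bar n)+\varphi(\bar n')$.
Define a measure $\lambda_\gamma$ on colored diagrams over $\gamma$ by the density
\begin{equation}\label{eq:lambda}
\eta^{2r(\gamma)}\prod_{\text{kinks}}t_{xy}\prod_{\text{bars}}\frac{U_x}{2}\;\frac1{m(0)!}
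\exp\Big\{-\int_0^1E(m(\tau))\,\df\tau-\Phi(\sigma)\Big\}
\end{equation}
with respect to the Lebesgue--Poisson measure for the bars and counting measure for everything else.
The point of the construction is that only $\Phi$ depends on the colors.

The \emph{profile} $p$ of $\sigma$ records $\gamma$, the colors of its kinks and ends, the function $n$, and the junction and type of each defect.
Its red weight is
\[
W(p)=\eta^{\#\text{red ends}}\prod_{\text{red kinks}}t_{xy}\prod_{\text{red departures}}\max\{1,n_x(\tau-)\}\;
e^{-\int E(n)\,\df\tau-\varphi(\bar n)},
\]
and its blue weight $W'(p)$ is defined in the same way.

\begin{lemma}\label{lem:count}
The colored diagrams with a given profile $p$ have $\lambda_\gamma$-measure at most $(2L)^jW(p)W'(p)$, where $j$ is the number of defects.
Profiles without defects correspond to the decompositions $\gamma=\omega+\omega'$ into a red and a blue configuration, and the measure is then exactly $w(\omega)w(\omega')$.
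\end{lemma}

\begin{proof}
Build the colored diagram while moving from time $0$ to time $1$.
There are $m(0)!/(n(0)!\,n'(0)!)$ choices for the initial colors.
At a grid point or an arrival, the new colors are determined by the profile and the earlier choices.
At a departure without a defect, the strand that stops has the color of the link.
It can be chosen in $n_x(\tau-)$ ways if the link is red, and in $n'_x(\tau-)$ ways if it is blue.
At a departure with a defect there are at most $2L$ choices.

A bar at $(x,\tau)$ has $n_x(\tau)n_x'(\tau)$ possible pairs of strands, and two possible colorings of its upper pieces.
These numbers depend only on the profile.
Summing over all finite sets of bars therefore gives the factor $\exp\{\int\sum_xU_xn_xn_x'\,\df\tau\}$.
Finally, $n(0)!\,n'(0)!$ gluings respect the colors.
The factorials cancel against the one in \eqref{eq:lambda}, and
\[
E(m)-\sum_xU_xn_xn_x'=E(n)+E(n').
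\]
This proves the bound.
Without defects, the red and blue parts are configurations.
Conversely, for any decomposition $\gamma=\omega+\omega'$, all the choices just counted are consistent with it, so equality holds.
\end{proof}

\subsection{Flips as worm moves}\label{ssec:flips}

Let $p$ be a profile with at most four defects.
Its red part is turned into a random configuration $\xi_p$, called its \emph{dressing}.
Keep the red kinks, the red ends and the function $n$.
Then treat each defect independently, as follows, where $(x,\tau)$ is its position.
\begin{itemize}
\item For a head defect, choose $\tau^*$ uniformly in the slab just above its cell, add a head $(x,\tau^*)$, and raise $n_x$ by one on $[\tau,\tau^*)$.
\item For a tail defect, choose $\tau_*$ uniformly in the slab just below its cell, add a tail $(x,\tau_*)$, and raise $n_x$ by one on $[\tau_*,\tau)$.
\end{itemize}
The new ends are called \emph{tips}.
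Each added interval continues a red line that stopped or started at a defect, so $\xi_p$ is a configuration.
For a junction $J$, let $\xi_{p,J}$ be obtained by additionally performing both operations at $J$.
This is called adding a \emph{spare pair}.
Put $\xi_{p,\emptyset}=\xi_p$, and let $\xi'_p$ be the independent dressing of the blue part, defined with the colors exchanged.

A dressing adds at most six intervals, each of length at most $2\delta$.
This cannot decrease a departure factor.
It raises $\int E\,\df\tau$ by at most $12\delta\Lambda(2L+7)\le1$, and $\varphi$ by at most $12\delta\Lambda^4\le1$.
Hence
\begin{equation}\label{eq:dress}
w(\xi_{p,J})\ge e^{-2}\eta^6W(p),\qquad w(\xi_p')\ge e^{-2}\eta^6W'(p),\qquad|\xi_{p,J}|\le2L+12 .
\end{equation}
These bounds do not depend on how many kinks the added intervals cross.

Call $p$ \emph{admissible} if it has at most four defects, $\xi_p\in\Omega$ and $\xi_p'\in\Omega^*$.
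These conditions do not depend on the times of the tips.
Fix a bounded measurable $f:\Omega\to\mathbb R$.
For $\xi\in\Omega$ with $|\xi|\le2L+12$, let
\[
g(\xi)=\int_\Omega\min\{w(\xi),w(\zeta)\}\,(f(\xi)-f(\zeta))^2\,\rho(\xi,\df\zeta),
\]
and let $g(\xi)=0$ for every other configuration.
By (H2),
\begin{equation}\label{eq:g}
\int g(\xi)\,\df\xi\lesssim Y\,\Dir(f).
\end{equation}
For admissible $p$, put $\hat f(p)=\Ex f(\xi_p)$ and $G(p)=\sum_J\Ex g(\xi_{p,J})$, where $J$ ranges over the junctions and $\emptyset$.
Functions and properties of profiles are also applied to colored diagrams.

The following lemma expresses the fact that a flip is realized by at most two moves of the algorithm.
Its proof is in Section~\ref{app:flip}.

\begin{lemma}\label{lem:flip}
If $\sigma$ and $\tilde\sigma$ are admissible and differ by the flip of one element, then
\[
\big(\hat f(\sigma)-\hat f(\tilde\sigma)\big)^2\lesssim\frac{G(\sigma)}{W(\sigma)}+\frac{G(\tilde\sigma)}{W(\tilde\sigma)} .
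\]
\end{lemma}

In setting (C), the flips must be ordered so that $\Phi$ stays under control.
This is done with a discrete form of the mountain climbing theorem, proved in Section~\ref{app:climb}.

\begin{lemma}\label{lem:climb}
Let $d_1,\dots,d_\ell\in[-\delta,\delta]$.
There is a sequence of at most $(\ell+1)^2$ cyclic intervals of $\{1,\dots,\ell\}$, beginning with the empty set and ending with the full set, such that consecutive intervals differ by one index, and each interval $F$ in the sequence satisfies
\[
\Big|\sum_{i\in F}d_i-\frac{|F|}{\ell}\sum_{i=1}^\ell d_i\Big|\le2\delta .
\]
\end{lemma}

\subsection{Polynomial convergence of the worm chain}\label{ssec:convergence}

The quantitative result is a weak Poincar\'e inequality in the sense of \citet{rw}, with an exponentially small remainder.

\begin{theorem}\label{thm:quantitative}
Assume {\rm(H1)} and {\rm(H2)}.
There is a constant $C$, depending only on $c_0$, such that every bounded measurable $f$ satisfies
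\[
\Var_\pi f\le\delta^{-C}\,\Dir(f)+e^{3\Lambda^5}2^{-L}\osc(f)^2,
\]
where $\osc(f)=\sup f-\inf f$.
\end{theorem}

\begin{proof}
If $\omega\sim\pi$ and $\omega'\sim\pi_0$ are independent, then $\Var_\pi f\le\Ex(f(\omega)-f(\omega'))^2$.
By \eqref{eq:tail}, \eqref{eq:g} and Lemma~\ref{lem:ratio}, it is enough to prove that
\begin{equation}\label{eq:goal}
I:=\iint(f(\omega)-f(\omega'))^2\,w(\omega)w(\omega')\,\df\omega\,\df\omega'\lesssim Y^*\int g(\xi)\,\df\xi ,
\end{equation}
where the integral is over $\omega\in\Omega$ and closed $\omega'$ with $|\omega|,|\omega'|\le L$.
By \eqref{eq:mecke} and Lemma~\ref{lem:count}, $I$ is the integral of $(f(\omega)-f(\omega'))^2$ with respect to $\df\gamma\,\lambda_\gamma(\df\sigma)$, over the defect-free colored diagrams whose red and blue parts are such a pair.

\emph{Step 1: paths.}
For each uncolored diagram, list its $\ell$ elements by a fixed measurable rule.
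The components are listed one after another, with the paths first.
A path is listed from one end to the other, and a cycle is listed in cyclic order starting from a \emph{base} segment.
For a cyclic interval $F$ of the list, let $\sigma^F$ be $\sigma$ with the elements of $F$ flipped.
When $F$ is the full list, $\sigma^F$ has no defects and its red part is $\omega'$.
Indeed, the closed curves, which are not flipped, contribute equally to $n$ and $n'$.

The defects of $\sigma^F$ are the junctions between an element of $F$ and an element outside $F$.
At most two of them lie between consecutive elements of the list.
Any other lies between the last and the first element of a partially flipped cycle, and there are at most two such cycles.
So $\sigma^F$ has at most four defects.

In (G), let $F$ run through the initial intervals of the list.
There is at most one path.
While it is being flipped, the red and blue dressings have at most two ends each.
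Afterwards the red dressing has at most two ends, and the blue one at most four.
Thus every $\sigma^F$ in the sequence is admissible.

In (C), every $\sigma^F$ is admissible.
Let $d_i$ be the change in $\bar n$ caused by flipping the $i$th element of $\sigma$.
It is zero for a link.
For a segment it is, up to sign, the difference between the times of its two junctions, so $|d_i|\le\delta$.
Let $F$ run through the sequence in Lemma~\ref{lem:climb}, and put $\theta=|F|/\ell$.
The red mean occupation of $\sigma^F$ is within $2\delta$ of $(1-\theta)\bar n(\omega)+\theta\bar n(\omega')$.
The blue one is within $2\delta$ of $\theta\bar n(\omega)+(1-\theta)\bar n(\omega')$.
Since $\varphi$ is convex and $\Lambda^4$-Lipschitz,
\[
\Phi(\sigma^F)\le\Phi(\sigma)+1 .
\]
This inequality is trivial in (G).

In both settings, the Cauchy--Schwarz inequality and Lemma~\ref{lem:flip} now give
\begin{equation}\label{eq:path}
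e^{-\Phi(\sigma)}(f(\omega)-f(\omega'))^2\lesssim\sum_{F:\ \sigma^F\text{ admissible}}e^{-\Phi(\sigma^F)}\frac{G(\sigma^F)}{W(\sigma^F)},
\end{equation}
where the sum is over cyclic intervals of the list.

\emph{Step 2: summation over diagrams.}
For a fixed uncolored diagram there are $\lesssim1$ cyclic intervals, and each map $\sigma\mapsto\sigma^F$ is injective.
Apart from $e^{-\Phi}$, the density \eqref{eq:lambda} does not depend on the colors.
Integrate \eqref{eq:path}, and apply first Lemma~\ref{lem:count} and then \eqref{eq:dress}.
The result is
\begin{equation}\label{eq:profiles}
I\lesssim\int_{|\gamma|\le2L}\sum_pG(p)W'(p)\,\df\gamma
\lesssim\int_{|\gamma|\le2L}\sum_{p,J}\Ex\big[g(\xi_{p,J})\,w(\xi_p')\big]\,\df\gamma ,
\end{equation}
where $p$ ranges over the admissible profiles over $\gamma$.

\emph{Step 3: encoding.}
Change variables in \eqref{eq:profiles} to $(\xi,\xi')=(\xi_{p,J},\xi_p')$.
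There are at most ten tips, and the joint density of their times is at most $\delta^{-10}$.
The events of $\xi$ and $\xi'$ are exactly the red events, the blue events and the tips.
By \eqref{eq:mecke}, the change of variables therefore costs only this density and the number of preimages of a pair $(\xi,\xi')$.

To recover a preimage, first specify which ends are tips.
The remaining events are those of $\gamma$, and their colors are known.
Next specify, for each tip, the time at which its interval is attached.
This is a grid time or the time of an event.
Removing the intervals gives $n$ and $n'$, and hence $\gamma$.
Finally, specify the defects, the junction $J$, and which tip belongs to which of them.
Each of these boundedly many choices has $\lesssim1$ options.
It follows that the right side of \eqref{eq:profiles} is $\lesssim\int g(\xi)\,\df\xi\int_{\Omega^*}w(\xi')\,\df\xi'$, which is \eqref{eq:goal}.
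\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f_k$ be the density of $\nu P^k$ with respect to $\pi$.
Then $f_{k+1}=P^*f_k$, $0\le f_k\le B$, and $v_k:=\Var_\pi f_k$ satisfies $v_0\le B$.
Take
\[
L=\lceil5\Lambda^5+2\log_2(B/\epsilon)\rceil,\qquad\delta=L^{-6}.
\]
Theorem~\ref{thm:quantitative} gives $v_k\le\delta^{-C}\Dir(f_k)+\epsilon^2$.
By \eqref{eq:lazy}, $v_{k+1}\le v_k-\Dir(f_k)$, and so $v_{k+1}-\epsilon^2\le(1-\delta^C)(v_k-\epsilon^2)$.
Consequently,
\[
4\|\nu P^k-\pi\|_{\rm TV}^2\le v_k\le Be^{-k\delta^C}+\epsilon^2 ,
\]
and $k\ge L^{6C}\log(B/\epsilon^2)$ steps suffice.
For the vacuum, take $B=e^{3\Lambda^5}$ and enlarge $c$.
The bounds on $\pi(\mathsf T)$ follow from Lemma~\ref{lem:ratio}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{A Metropolis worm sampler}\label{ssec:metropolis}

Even before unavailable moves are discarded, the total mass of $\rho(\xi,\cdot)$ is at most
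\[
\Lambda+r^2+r+r\Lambda+2rK\le(\Lambda+|\xi|)^2 .
\]
Put $R(\xi)=2(\Lambda+|\xi|)^2$.
From $\xi$, propose $\zeta$ according to the sub-probability measure $\rho(\xi,\cdot)/R(\xi)$.
If $\zeta\in\Omega$, accept it with probability
\[
\min\Big\{1,\frac{w(\zeta)R(\xi)}{w(\xi)R(\zeta)}\Big\}.
\]
In every other case, stay at $\xi$.
By \eqref{eq:mecke}, the measure $\df\xi\,\rho(\xi,\df\zeta)$ is symmetric.
The chain is thus a reversible jump algorithm \citep{green}, and (H1) holds.
A move changes $|\xi|$ by at most two, so (H2) holds with $c_0=3$.

Running times will be counted in a model where real arithmetic, exponentials and uniform random numbers have unit cost.
A step costs polynomially many operations in $\Lambda+|\xi|$, and $|\xi|\le2k$ after $k$ steps from the vacuum.
Repeating independent runs, each with error a small multiple of $\epsilon\Lambda^{-c}$, until one finishes in $\mathsf T$ gives the following.

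\begin{proposition}\label{pro:sampling}
The grand canonical and the canonical world-line measures can be sampled within total variation distance $\epsilon$ in expected time polynomial in $\Lambda+\log(1/\epsilon)$.
\end{proposition}

\subsection{Strictly local updates}\label{ssec:local}

Implementations often let an update involve only the events next to the worm.
Call a move \emph{local} if the interior of its time interval contains no event, except that a shift may pass over one event.
For such samplers the proof gives polynomial mixing from a warm start.

\begin{proposition}\label{pro:local}
In setting {\rm(G)}, assume {\rm(H1)}, and assume {\rm(H2)} with $\rho$ restricted to local moves.
If $\nu\le B\pi$, then $\|\nu P^k-\pi\|_{\rm TV}\le\epsilon$ for $k\ge(\Lambda B/\epsilon)^c$, where $c$ depends only on $c_0$.
\end{proposition}

\begin{proof}
Call $(\omega,\omega')$ separated if the times of the events of $\omega+\omega'$ are at mutual distance at least $s=30\delta$.
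Suppose that $|\omega|,|\omega'|\le L$.
Condition on the initial occupations and on the time-ordered list of the $j\le3L$ colored events, without their times.
The gaps $u_0,\dots,u_j$ into which the events cut $[0,1]$ have a density proportional to $\exp(-\sum_iu_iE_i)$ on the simplex, with $|E_i|\le2L^3$.
The map $u_i\mapsto s+(1-(j+1)s)u_i$ sends the simplex onto the set where all gaps are at least $s$.
Its Jacobian is $(1-(j+1)s)^j$, and it changes the exponent by at most $4(j+1)sL^3$.
Thus the pair fails to be separated with conditional probability $O(L^4\delta)$.

Repeat the proof of Theorem~\ref{thm:quantitative} for separated pairs, with $g$ defined by local moves only.
Call a segment remote if its slab is at distance at least $5\delta$ from every event time.
A cycle with no remote segment stays within $6\delta$ of a single event time.
It contains at most one kink, and hence none, because it must return to its site.
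It is then a closed curve on one site within a short time interval, and flipping it does not change the red configuration.
Omit such cycles from the list, and give each remaining cycle a remote base.

Now every move used in the proof of Lemma~\ref{lem:flip} along the path is local.
Each open or close takes place within $2\delta$ of a base slab or of an original end.
Each anti-jump takes place within $2\delta$ of its kink.
The stationary tip is at distance at least $4\delta$ from all events of $\gamma$, so it lies in no anti-jump interval, and a shift, whose length is at most $2\delta$, passes at most one event.

Theorem~\ref{thm:quantitative} therefore holds with the additional remainder $O(L^4\delta)\osc(f)^2$.
Conclude as in the proof of Theorem~\ref{thm:main}, with the same $L$, and with $1/\delta$ a sufficiently large constant multiple of $L^6\lceil B^2/\epsilon^2\rceil$.
\end{proof}

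\subsection{The canonical partition function}\label{ssec:partition}

\begin{proposition}\label{pro:partition}
For $N<\Lambda$, the number $Z_N$ can be estimated within relative error $\epsilon$, with probability at least $3/4$, in time polynomial in $\Lambda/\epsilon$.
\end{proposition}

\begin{proof}
For $0\le i\le\Lambda^2$, let $z_i$ be the value of $Z_N$ when all hopping amplitudes are multiplied by $i/\Lambda^2$.
The number $z_0$ is the coefficient of $u^N$ in $\prod_x\sum_{j\le N}u^j\exp\{\mu_xj-U_x\binom j2\}$, and can be computed directly.
The ratio $z_{i-1}/z_i$ is the mean of $(1-1/i)^K\in[0,1]$ under the $i$th canonical world-line measure, where $0^0=1$.
The hopping operator has norm at most $\Lambda N\le\Lambda^2$ on $N$ particles, so this ratio is at least $1/e$.
By Proposition~\ref{pro:sampling} and Hoeffding's inequality, polynomially many samples estimate all the ratios within relative error $\epsilon/(4\Lambda^2)$ with high probability.
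Dividing $z_0$ by the product of the estimates gives the result.
\end{proof}

\section{Discussion}\label{sec:discussion}

Two features of the model are essential to the proof.
Repulsion makes the weights of the bars nonnegative.
The on-site form of the interaction allows a loop to turn around without changing site.
Interactions between different sites are not covered.
Neither is the hard-core limit, since the bounds grow polynomially in $U_x$.

For strictly local updates, only mixing from a warm start has been proved.
Implementations that place the worm infinitesimally close to a kink, such as that of \citet{sadoune}, do not literally satisfy (H2), and would need a separate comparison.
It would also be of interest to know whether a single worm suffices at fixed particle number, and to obtain realistic exponents on regular lattices.

\begin{thebibliography}{99}\small
\bibitem[Aizenman and Nachtergaele(1994)]{an} Aizenman, M. and Nachtergaele, B. (1994). Geometric aspects of quantum spin states. \emph{Comm. Math. Phys.} 164, 17--63.
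\bibitem[Becker et~al.(2026)]{becker} Becker, S., Rouz\'e, C. and Salzmann, R. (2026). Simulating thermal properties of Bose--Hubbard models on a quantum computer. arXiv:2604.06077.
\bibitem[Bravyi and Gosset(2017)]{bravyi} Bravyi, S. and Gosset, D. (2017). Polynomial-time classical simulation of quantum ferromagnets. \emph{Phys. Rev. Lett.} 119, 100503.
\bibitem[Collevecchio et~al.(2016)]{cght} Collevecchio, A., Garoni, T.~M., Hyndman, T. and Tokarev, D. (2016). The worm process for the Ising model is rapidly mixing. \emph{J. Stat. Phys.} 164, 1082--1102.
\bibitem[Crosson and Harrow(2021)]{crosson} Crosson, E. and Harrow, A.~W. (2021). Rapid mixing of path integral Monte Carlo for 1D stoquastic Hamiltonians. \emph{Quantum} 5, 395.
\bibitem[Fill(1991)]{fill} Fill, J.~A. (1991). Eigenvalue bounds on convergence to stationarity for nonreversible Markov chains, with an application to the exclusion process. \emph{Ann. Appl. Probab.} 1, 62--87.
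\bibitem[Fisher et~al.(1989)]{fisher} Fisher, M.~P.~A., Weichman, P.~B., Grinstein, G. and Fisher, D.~S. (1989). Boson localization and the superfluid-insulator transition. \emph{Phys. Rev. B} 40, 546--570.
\bibitem[Green(1995)]{green} Green, P.~J. (1995). Reversible jump Markov chain Monte Carlo computation and Bayesian model determination. \emph{Biometrika} 82, 711--732.
\bibitem[Jerrum and Sinclair(1989)]{js} Jerrum, M. and Sinclair, A. (1989). Approximating the permanent. \emph{SIAM J. Comput.} 18, 1149--1178.
\bibitem[McQuillan(2013)]{mcquillan} McQuillan, C. (2013). Approximating Holant problems by winding. arXiv:1301.2880.
\bibitem[Morris and Sinclair(2004)]{morris} Morris, B. and Sinclair, A. (2004). Random walks on truncated cubes and sampling 0-1 knapsack solutions. \emph{SIAM J. Comput.} 34, 195--226.
\bibitem[Prokof'ev et~al.(1998)]{pst} Prokof'ev, N.~V., Svistunov, B.~V. and Tupitsyn, I.~S. (1998). Exact, complete, and universal continuous-time worldline Monte Carlo approach to the statistics of discrete quantum systems. \emph{JETP} 87, 310--321.
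\bibitem[Rayudu and Takahashi(2025)]{rayudu} Rayudu, C. and Takahashi, J. (2025). Fast mixing of operator-loop path-integral quantum Monte Carlo for stoquastic XY Hamiltonians. arXiv:2509.21683.
\bibitem[R\"ockner and Wang(2001)]{rw} R\"ockner, M. and Wang, F.-Y. (2001). Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups. \emph{J. Funct. Anal.} 185, 564--603.
\bibitem[Rousseau(2008)]{rousseau} Rousseau, V.~G. (2008). Stochastic Green function algorithm. \emph{Phys. Rev. E} 77, 056705.
\bibitem[Sadoune and Pollet(2022)]{sadoune} Sadoune, N. and Pollet, L. (2022). Efficient and scalable path integral Monte Carlo simulations with worm-type updates for Bose--Hubbard and XXZ models. arXiv:2204.12262.
\bibitem[Ueltschi(2013)]{ueltschi} Ueltschi, D. (2013). Random loop representations for quantum spin systems. \emph{J. Math. Phys.} 54, 083301.
\bibitem[Whittaker(1966)]{whittaker} Whittaker, J.~V. (1966). A mountain-climbing problem. \emph{Canad. J. Math.} 18, 873--882.
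\end{thebibliography}

\newpage
\begin{center}{\bf\Large Supplement: Technical Proofs}\end{center}
\appendix

\section{Proof of Lemma~\ref{lem:size}}\label{app:size}

Fix $M(0)=M$ and the positions of $r$ heads and $r$ tails.
These determine the function $M(\tau)$, whose oscillation is at most $r$.
By the Dyson expansion, integrating $w$ over the kinks and $n(0)$ gives $\eta^{2r}e^{-\varphi(\bar n)}$ times the trace of a product.
The product has $2r$ creation or annihilation operators, each of norm at most $\sqrt{M+r}$ on the relevant sector.
They are interlaced with operators $e^{-u_iH_{M_i}}$, where $\sum_iu_i=1$.
The Schatten $(1/u_i)$-norm of $e^{-u_iH_{M_i}}$ is $Z_{M_i}^{u_i}$.
H\"older's inequality for traces yields
\begin{equation}\label{eq:holder}
\int_{r(\xi)=r,\,M(0)=M}w\,\df\xi\le\frac{(\eta\Lambda)^{2r}(M+r)^r}{r!^2}\,
\sup\exp\Big\{\int_0^1\log Z_{M(\tau)}\,\df\tau-\varphi(\bar n)\Big\},
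\end{equation}
where the supremum is over the positions of the ends.

The factor $2^{K+r}$ is absorbed by doubling $t$ and $\eta^2$.
After this doubling,
\[
H_M\ge-3\Lambda M+\frac1{2\Lambda}\Big(\frac{M^2}{\Lambda}-M\Big),
\]
and the $M$-particle sector has dimension at most $\Lambda^M$.
Hence $\log Z_M\le4\Lambda M-M^2/(2\Lambda^2)\le13\Lambda^4-2M$.
Since $M(\tau)\ge M-r$ and $(M+r)^r/r!\le e^{M+r}$, the integral in the lemma is at most
\[
\sum_{M,r\ge0}2^M\,\frac{(2\Lambda^2)^r}{r!}\,e^{M+r}\,e^{13\Lambda^4-2M+2r}
=\frac{e^{13\Lambda^4+2e^3\Lambda^2}}{1-2/e}\le e^{14\Lambda^4}.
\]

\section{Proof of Lemma~\ref{lem:ratio}}\label{app:ratio}

In (G), \eqref{eq:holder} gives $Y^*\le15\Lambda^4\sum_M(M+4)^2Z_M$.
The sum is $Y_0$ times the mean of $(M(0)+4)^2$ under $\pi_0$.
By \eqref{eq:tail}, this mean is $O(\Lambda^{10})$.

Setting (C) requires an approximate log-concavity in the particle number:
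\begin{equation}\label{eq:concave}
Z_{a+1}Z_b\le(b+1)|V|\,Z_aZ_{b+1},\qquad a\ge b\ge0 .
\end{equation}
To prove this, carry out the construction of Section~\ref{ssec:decomposition} on the interval $[0,1]$, with no ends, no defects, no gluing and no size restriction.
Drop $\Phi$ and $1/m(0)!$ from \eqref{eq:lambda}.
By the count in Lemma~\ref{lem:count}, the colored diagrams with initial occupations $(n,n')$ and final occupations $(\tilde n,\tilde n')$ have total measure
\[
\frac{(n+n')!}{n!\,n'!}\,T(n,\tilde n)\,T(n',\tilde n').
\]
The components of such a diagram are loops, and arcs whose endpoints are at times $0$ or $1$.
The color changes exactly when the direction does.
So an arc from time $0$ to time $0$ has one red and one blue endpoint, while an arc from $0$ to $1$ has endpoints of the same color.

Take $(\tilde n,\tilde n')=(n,n')$, with $a+1$ red and $b$ blue particles.
At least $a+1-b$ arcs run from a red endpoint $(x,0)$ to a red endpoint $(y,1)$, for some sites $x$ and $y$.
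Flipping such an arc gives initial occupations $(n-e_x,n'+e_x)$ and final occupations $(n-e_y,n'+e_y)$.
Given the result, the arc can be chosen in at most $\min\{n'_x,n'_y\}+1\le\sqrt{(n_x'+1)(n_y'+1)}$ ways.
Using \eqref{eq:dyson} and canceling factorials gives
\[
(a+1-b)\,q(n)q(n')\le\sum_{x,y}\sqrt{n_xn_y}\;Q(n-e_x,n-e_y)\,Q(n'+e_x,n'+e_y),
\]
where $q(n)=Q(n,n)$, and terms with a negative occupation are zero.
The matrix $Q$ is positive semi-definite, so $Q(n,\tilde n)^2\le q(n)q(\tilde n)$.
The right side is therefore at most
\[
\Big(\sum_x\sqrt{n_x\,q(n-e_x)\,q(n'+e_x)}\Big)^2\le(a+1)\sum_xq(n-e_x)\,q(n'+e_x).
\]
Summing over $n$ and $n'$, and using $(a+1)/(a+1-b)\le b+1$, proves \eqref{eq:concave}.

Put $h_a=\log(Z_{a+1}/Z_a)$.
By \eqref{eq:concave}, $h_a\le h_b+2\log\Lambda$ whenever $b\le\min\{a,N\}$.
It follows that, for every $M$,
\[
\log Z_M\le\log Z_N+h_N(M-N)+2|M-N|\log\Lambda .
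\]
For $M\le\Lambda$, one has $|\log Z_M|\le\|H_M\|+M\log\Lambda\le\Lambda^3$.
Thus $|h_N|+2\log\Lambda+2\le\Lambda^4$.
Since $|M(\tau)-\bar n|\le r$ for all $\tau$, the exponent in \eqref{eq:holder} is at most
\[
\log Z_N-2|\bar n-N|+2r\log\Lambda\le\log Z_N-2|M-N|+2r+2r\log\Lambda .
\]
Also, $(M+r)^r/r!\le\Lambda^re^{(M+r)/\Lambda}\le\Lambda^re^{1+|M-N|+r}$.
With $\eta=\Lambda^{-4}$, this gives
\[
Y^*\le eZ_N\sum_{M\ge0}e^{-|M-N|}\sum_{r\ge0}\frac{(e^3\Lambda^{-3})^r}{r!}\le7Z_N .
\]
Finally, $Z_N\le Y_0$ because $\varphi(N)=0$.

\section{Proof of Lemma~\ref{lem:flip}}\label{app:flip}

Let $\xi$ and $\zeta$ be random elements of $\Omega$ with $|\xi|\le2L+12$.
Suppose that the conditional law of $\zeta$ given $\xi$ is at most $\delta^{-2}\rho(\xi,\cdot)$, and that $W\lesssim\min\{w(\xi),w(\zeta)\}$ for a number $W>0$.
By the definition of $g$,
\begin{equation}\label{eq:move}
\Ex(f(\xi)-f(\zeta))^2\lesssim\Ex g(\xi)/W .
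\end{equation}
The condition on the law holds for a specified close or anti-jump.
It also holds for a shift or an open in which the new times are independent and uniform in specified slabs.
All intervals below have length at most $4\delta<\Delta$.

The dressings of $\sigma$ and $\tilde\sigma$ will be coupled through at most two such moves.
Each move starts from a dressing of $\sigma$ or $\tilde\sigma$, possibly with a spare pair, and \eqref{eq:move} is applied with the corresponding red weight.
The lemma then follows from Jensen's inequality.
Tips of defects that are not affected by the flip are kept equal.

\emph{Flipping a segment.}
Orient the segment upward on its blue pieces and downward on its red pieces.
Let $x$ be its site, and let $\tau_1$ and $\tau_2$ be the times of its initial and final junctions, ordered within its slab.
The flip adds one to $n_x$ on $[\tau_1,\tau_2)$ if $\tau_1\le\tau_2$, and subtracts one on $[\tau_2,\tau_1)$ otherwise.
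At the initial junction it creates a tail defect or removes a head defect.
At the final junction it creates a head defect or removes a tail defect.

If one defect is created and one is removed, they have the same type and the same cell.
Giving them the same tip makes the two dressings equal.
Otherwise, the dressing with two more defects is equal in law to the other dressing with a spare pair in this cell.
It is reached by an open, and \eqref{eq:dress} supplies the bound on the weights.

\emph{Flipping a link.}
Assume that the link is red in $\sigma$.
The function $n$ is the same for both colorings.
So $W(\sigma)\le2L\Lambda\,W(\tilde\sigma)$, and $W(\sigma)=W(\tilde\sigma)$ if the link is a grid point.
Together with \eqref{eq:dress}, this gives the bound on the weights in each of the following cases.
\begin{enumerate}
\item[(i)] \emph{A grid point whose two pieces differ in color.}
A defect passes from one side of the grid point to the other.
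Its tip moves to an adjacent slab, which is a shift.

\item[(ii)] \emph{A grid point whose two pieces have the same color.}
One coloring has no defect there, and the other has a head defect and a tail defect.
An open leads from the first dressing to the second.

\item[(iii)] \emph{An end whose piece is red.}
In $\tilde\sigma$ the end is replaced by a defect of the same type.
A shift leads from $\xi_\sigma$ to $\xi_{\tilde\sigma}$.

\item[(iv)] \emph{An end whose piece is blue.}
In $\sigma$ the end is accompanied by a defect of the opposite type.
Closing the end with the tip of this defect leads from $\xi_\sigma$ to $\xi_{\tilde\sigma}$.

\item[(v)] \emph{A kink whose two pieces differ in color.}
A defect passes from one site of the kink to the other, within the same slab.
Keep the time of its tip.
An anti-jump leads from $\xi_\sigma$ to $\xi_{\tilde\sigma}$.

\item[(vi)] \emph{A kink $(x,y,\tau)$ with two blue pieces.}
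In $\xi_\sigma$ there is a tail tip on $x$, followed by the kink and a head tip on $y$.
An anti-jump of this head gives $\xi_{\tilde\sigma}$ with a spare pair at the junction on $x$.
A close removes that pair.

\item[(vii)] \emph{A kink $(x,y,\tau)$ with two red pieces.}
An open adds to $\xi_\sigma$ a spare pair at the junction on $y$.
An anti-jump of its head deletes the kink, and leaves a head tip on $x$ and a tail tip on $y$.
This is $\xi_{\tilde\sigma}$.
\end{enumerate}
In (vi) and (vii), the intermediate configuration has as many ends as one of $\xi_\sigma$ and $\xi_{\tilde\sigma}$, so it lies in $\Omega$.

\section{Proof of Lemma~\ref{lem:climb}}\label{app:climb}

Subtract the average from each $d_i$ and extend the sequence periodically.
The partial sums $S_i$, $i\in\mathbb Z$, are then periodic, with increments at most $2\delta$ in absolute value.
If they are constant, the initial intervals have the required property.
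Otherwise, rotate the indices so that $S_0$ is the minimum, and let $S_b$ be the maximum, where $0<b<\ell$.

To each lattice point $(i,j)\in[0,b]\times[0,\ell-b]$, attach the cyclic interval $\{-j+1,\dots,i\}$.
Its centered sum is $\psi(i,j)=S_i-S_{-j}$.
Call the point good if $|\psi(i,j)|\le2\delta$.
The corners $(0,0)$ and $(b,\ell-b)$ are good, and correspond to the empty and the full interval.
Moreover, $\psi\ge0$ on the boundary arc $\{j=0\}\cup\{i=b\}$, and $\psi\le0$ on the boundary arc $\{i=0\}\cup\{j=\ell-b\}$.

Suppose that no nearest-neighbor path of good points joins the two corners.
By planar duality, the two boundary arcs are then joined by a path of points that are not good, with diagonal steps allowed.
Along this path $\psi$ passes from above $2\delta$ to below $-2\delta$ in a single step.
This is impossible, because one step changes $\psi$ by at most $4\delta$.
Hence a self-avoiding path of good points joins the corners, and it has at most $(\ell+1)^2$ points.

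\end{document}
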